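# Scaling limit of the ferromagnetic and spiral states in the Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hubbard model with a fixed number of holes on a periodic lattice of side $L$, in dimension $d\ge2$, is proved to have a continuum limit when $U/t$ is of order $L^{d+2}$ or larger. The limit describes spinless fermions in a classical spin texture whose stiffness is reduced by a lattice factor, $1/(\pi-1)$ on the square lattice. It shows that two holes at $U=\infty$ form a planar spiral that winds once around the system, and gives its energy. For one hole it gives the Nagaoka threshold with its sharp constant. The total spin jumps there by a finite fraction, to a partially polarized state rather than to an antiferromagnet.

---

Which state replaces Nagaoka's ferromagnet when its hypotheses are relaxed is a basic question about itinerant magnetism. Nagaoka's theorem [1] gives a fully polarized ground state for one hole in the half-filled Hubbard model at $U=\infty$. A finite $U$ or a second hole brings in competing states so close in energy that neither change is easy to control.

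Much of the work on finite $U$ tests the ferromagnet against one reversed spin [2]. Ioffe and Larkin, and Emery, Kivelson and Lin, argued that phase separation comes first [3]. Eisenberg *et al.* [4] supported this by diagonalization and a semiclassical calculation. They predicted an antiferromagnetic (AF) bubble, with a large jump in the total spin, at $J=4t^2/U$ of order $t\delta^2$, where $\delta$ is the hole density. Comparisons with trial states, however, bound the stable region from one side only.

Finite clusters have given the most detailed picture. Kusakabe and Aoki [5] inferred from them that on $N$ sites of the square lattice Nagaoka's state gives way directly to an AF state of minimal spin, at $U_c>(4t/\pi)N\ln N$. They estimated the gap to that state at $U=\infty$ to be at most of order $t/\ln N$. For two holes they found a spiral, as proposed by Douçot and Wen [6], and they fitted both crossovers to $J_c\propto\delta^{1.7}$. It is known that two holes are not fully polarized [7], but to our knowledge their ground state has not been determined. A spiral of classical spins is degenerate with the ferromagnet at leading order [4], so the outcome depends on the spin flips that dress the holes. This dressing has been calculated for one hole in a prescribed twist [8].

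Our aim is (i) to derive the large-$L$ limit for any fixed number of holes, with matching upper and lower bounds, and (ii) to use it for one and two holes. For one hole we prove $U_c/t=[4\alpha/g_1+o(1)]L^{d+2}$, with $\alpha$ and $g_1$ defined below. We show that the state below $U_c$ is partially polarized, and that the minimal-spin gap at $U=\infty$ is of exact order $t/L^2$. For two holes we prove that the spiral is the ground state down to a coupling of the same order $L^{d+2}$. On the square lattice its energy is
$$E=-8t+\Big[\frac{2\pi^3}{\pi-1}+o(1)\Big]\frac tN .$$

We begin with the formulation. Set $t=1$ and take $N-n$ electrons on $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$, $L$ even and $N=L^d$. The Hamiltonian $H$ has nearest-neighbor hopping $T$ and on-site repulsion $U\le\infty$. Let $s_b$ project on the spin singlet of the bond $b$. Let $\alpha$ be the largest eigenvalue per site of $\sum_bs_b$ at half filling, in the limit of infinite volume. We consider
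$$L\to\infty,\qquad n\text{ fixed},\qquad 4\alpha L^{d+2}/U\to g\in[0,\infty).$$
The letter $e$ runs over the unit vectors $e_1,\dots,e_d$. Functions on $\Lambda$ are regarded as step functions on the unit torus $\mathbb T^d$, and we pass to subsequences freely. Define
$$f=\frac{2-\mathcal R}{2+\mathcal R},\qquad \mathcal R=\int_{[-\pi,\pi]^d}\frac{d^dk}{(2\pi)^d}\,\frac{1-\cos2k_1}{\sum_i(1-\cos k_i)} .$$
This $f\in(0,1)$ is the Bardeen–Herring correlation factor of vacancy diffusion [9]. For $d=2$, $\mathcal R=2-4/\pi$ and $f=1/(\pi-1)$.

A *texture* is a measurable map $\mathbf m:\mathbb T^d\to\mathbb R^3$ with $|\mathbf m|\le1$. Put $p=\frac12(1+\mathbf m\cdot\boldsymbol\tau)$, where $\boldsymbol\tau$ denotes the transposed Pauli matrices. An *orbital* is a function $\varphi\in H^1(\mathbb T^d;\mathbb C^2)$ with $p\varphi=\varphi$, so it vanishes where $|\mathbf m|<1$. Its energy is
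$$\mathcal T(\varphi)=\int|p\nabla\varphi|^2+f\,|(1-p)\nabla\varphi|^2 .$$
Let $\Sigma_n(\mathbf m)$ be the minimum of $\sum_j\mathcal T(\varphi_j)$ over $n$ orthonormal orbitals, or $\infty$ if there are none. Set
$$\mathcal E(\mathbf m)=\Sigma_n(\mathbf m)-g\,v(\mathbf m),\qquad v(\mathbf m)=\big|\{|\mathbf m|<1\}\big| .$$

Write $\boldsymbol\sigma_x=2\mathbf S_x$. For continuous $\boldsymbol\xi$, the operators $M(\boldsymbol\xi)=N^{-1}\sum_x\boldsymbol\xi(x/L)\cdot\boldsymbol\sigma_x$ commute up to $O(1/N)$ and have norm at most $\|\boldsymbol\xi\|_{L^1}+o(1)$. Along a subsequence of any sequence of states, their joint moments therefore converge to those of $\int\boldsymbol\xi\cdot\mathbf m$ under a probability measure $\mu$ on textures, taken with the weak\* topology. We call the points of $\operatorname{supp}\mu$ *limit textures*.

**Theorem 1.** *The ground-state energy $E_L$ satisfies $L^2(E_L+2dn)\to\min\mathcal E$. Every limit texture of ground states minimizes $\mathcal E$. If $g>0$, it vanishes almost everywhere on $\{|\mathbf m|<1\}$.*

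We first remove double occupancy. A sign change on one sublattice gives $T=+\sum(c^\dagger_{x\nu}c_{y\nu}+{\rm h.c.})$. On the space without double occupancy let $h_x$ project on a hole at $x$, and put $h_A=\sum_{x\in A}h_x$ and $\chi_{xy}=h_x+h_y-h_xh_y$. For a permutation $\pi$ of sites, let $\Pi_\pi$ be $\operatorname{sgn}\pi$ times its second quantization. A transposition $\Pi_{xy}$ exchanges two spins, exchanges a spin with a hole, and equals $-1$ on two holes. The projected hopping is $K-2dn$, where
$$K=\sum_b\chi_b(1-\Pi_b)\ge0 .$$

Let $P_0$ project on this space and let $\bar P=1-P_0$. Then $P_0T\bar PTP_0=4\sum_bs_b+R$. The three-site term $R$ obeys
$$\pm R\le C\sum h_xs_b,\tag{1}$$
with the sum over bonds $b$ adjacent to $x$, so that $\|R\|\le Cn$. Since $\|T\|\le CN$, for $|E|\le CN$ we may replace $(\bar PH\bar P-E)^{-1}$ in the Schur complement by $1/U$, at a total cost $O(N^2/U^2)=O(L^{-4})$. A ground state also has $\|\bar P\Psi\|\le C\sqrt N/U$. It therefore suffices to treat states whose energy is within $o(1)$ of the minimum of
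$$\mathcal H=L^2K-(g/\alpha)\,\bar s,\qquad \bar s=N^{-1}\sum_bs_b .$$

Two lemmas describe the motion of a hole. The first uses a path comparison familiar from the fifteen puzzle [10]. Let $P_A$ project on the vectors invariant under all permutations of $A$. Such vectors have at most one hole in $A$. Let $F_A\le P_A$ project on those with no hole in $A$.

**Lemma 1.** *For every $\Psi$, all $r,r'$, and every cube $A$ of side $\ell$,*
$$\sum_x\|h_x(1-\Pi_{x+r,x+r'})\Psi\|^2\le C(|r|^2+|r'|^2)\langle K\rangle,\tag{2}$$
$$\sum_y\langle h_{A+y}(1-P_{A+y})\rangle\le C\ell^{2d+2}\langle K\rangle.\tag{3}$$

*Proof.* Let $B$ be a cube of side 3 and $K_B$ the part of $K$ inside it. Suppose that $K_B\Psi=0$ and $h_B\ge1$ on $\Psi$. Adjacent holes are excluded, and hops preserve the norms of the components of $\Psi$, so $B$ contains exactly one hole.

A circuit of this hole around a plaquette permutes three spins cyclically. A cyclically invariant state of three spins $\frac12$ is symmetric. Since $B$ stays connected when the two ends of a bond are removed, $\Pi_b\Psi=\Psi$ for every $b\subset B$. By finite dimensionality, for arbitrary $\Psi$, $x\in B$ and any permutation $\pi$ of $B$,
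$$\|h_x(1-\Pi_\pi)\Psi\|\le C\langle K_B\rangle^{1/2}.$$

If $\pi=\pi_k\cdots\pi_1$ and $x_i=\pi_ix_{i-1}$, telescoping gives
$$\|h_{x_k}(1-\Pi_\pi)\Psi\|\le\sum_i\|h_{x_i}(1-\Pi_{\pi_i})\Psi\|.$$
The two ends of a path, one of which holds a hole, can be exchanged in three trips. The hole walks to the last site but one. It walks back, carrying the content of the last site with it. It then walks to the last site, which restores the interior.

Each move permutes at most three consecutive sites, one of which holds the hole, and each location is used a bounded number of times. Cauchy–Schwarz and a sum over translations give (2) for $r'=0$. Three such exchanges give the general case.

In any unitary representation, $1-P_A\le|A|^{-1}\sum_{\{u,u'\}\subset A}(1-\Pi_{uu'})$ [11]. Multiplying by $h_A$ and using (2) gives (3). ∎

When a hole hops by $e$, a spin at relative position $r\ne0$ moves to relative position $\theta_er$, where $\theta_er=r-e$ for $r\ne e$ and $\theta_ee=-e$. We regard the pairs $(e,r)$ as the edges $r\to\theta_er$ of a graph.

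**Lemma 2.** *For $\epsilon>0$ there are finitely supported functions $w^i(r)$ and divergence-free flows $j^i_e(r)$, $i=1,\dots,d$, with the following properties.*

*(a) The edge functions $\Delta^i_e(r)=w^i(\theta_er)-w^i(r)-\delta_{r,e}\delta_{e,e_i}$ are mutually orthogonal, and $\|\Delta^i\|^2\le f+\epsilon$.*

*(b) The $j^i$ are mutually orthogonal, $\sum_rj^i_e(r)=\delta_{e,e_i}$, and $\|j^i\|^2\le f^{-1}+\epsilon$.*

*Proof.* On $\mathbb Z^d$ take the unit flow along $e_i\to0\to-e_i$. By Fourier transformation it splits into a gradient of squared norm $\mathcal R$ and a divergence-free part of squared norm $2-\mathcal R$. Each part is a limit of finitely supported ones of the same kind. These may be taken odd under reflection of the $i$th coordinate and even under the other reflections, which gives the orthogonality. They then vanish on the other edges at the origin.

Replace the two edges $e_i\to0\to-e_i$ by a single edge. A multiple of the gradient with total increment $a$ along them gives
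$$\|\Delta^i\|^2=a^2/\mathcal R-a^2/2+(a-1)^2,$$
whose minimum is $f$. The multiple of the divergence-free part with $j^i_{e_i}(e_i)=-1$ has squared norm $4/(2-\mathcal R)-1=1/f$. Testing its divergence against the coordinate functions gives $\sum_rj^i_e(r)=-j^i_e(e)$. ∎

We now prove the upper bound, $\limsup\min\mathcal H\le\mathcal E(\mathbf m)$. Let $Z=(\varphi_1,\dots,\varphi_n)$ realize $\Sigma_n(\mathbf m)$. Its values are $2\times n$ matrices of rank at most one. Where $Z\neq0$ we have $p=ZZ^\dagger/|Z|^2$, and $\nabla Z=0$ almost everywhere else. Hence $\sum_j\mathcal T(\varphi_j)$ depends only on $Z$, and is $H^1$-continuous on such functions.

We may make $Z$ smooth. There are $C\lambda$-Lipschitz functions that differ from $Z$ on sets of measure $o(\lambda^{-2})$ [12]. Compose them with the Lipschitz retraction $Z\mapsto(ZZ^\dagger-z_2^2)Z/z_1^2$ onto rank at most one, where $z_1\ge z_2$ are the singular values. The results converge to $Z$ in $H^1$. Next multiply by $(1-\epsilon/|Z|)_+$, so that $p$ is Lipschitz near the support. Mollify $p$ and take its top spectral projection, apply this to the mollified $Z$, and orthonormalize the columns.

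With an arbitrarily small change of energy, we obtain a finite union of cubes $O$ with $|O|\le1-v(\mathbf m)+\epsilon$. The projection $p$ is smooth near $\bar O$, and the orbitals are smooth and compactly supported in the interior of $O$.

Choose unit vectors $z_y$ in the range of $p(y/L)$. For $X=\{x_1,\dots,x_n\}$ define a half-filled state $|X\rangle$ as follows. At $y\in LO\setminus X$ its spinor is the normalized complex conjugate of
$$p\Big(L^{-1}\big[y+\textstyle\sum_jw(y-x_j)\big]\Big)z_y,\qquad w=(w^1,\dots,w^d).$$
At $y\in X$ it is $\bar z_y$. Outside $LO$ it is a product of Heisenberg ground states of large cubes. Take
$$\Psi=N^{-n/2}\sum_{x_1,\dots,x_n}\ \prod_j\Big(\sum_\nu\varphi_{j\nu}(x_j/L)\,c_{x_j\nu}\Big)|X\rangle .$$
The phases of the $z_y$ affect only the overall phase, so we may calculate in a smooth local gauge. The amplitudes are Slater determinants, and $\|\Psi\|\to1$.

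Consider $h_x(\Pi_{x,x+e}-1)\Psi$ when the other holes are outside the range of $w$. To first order, the hop changes the spinor at $x+r$ as if its argument were displaced by $\Delta_e(r)/L$, and $\sum_r\Delta_e(r)=-e$. The component with no reversed spin therefore carries the factor $L^{-1}z^\dagger\partial_e\varphi_j$. The component with the spin at $x+r$ reversed carries a factor of modulus $L^{-1}|\sum_i\Delta^i_e(r)(1-p)\partial_i\varphi_j|$. These components are orthogonal.

Configurations with two nearby holes form a fraction $O(1/N)$ of the total. Their determinants are $O(1/L)$, so they contribute $O(L^{-2}/N)$ to $K$. Lemma 2(a) now gives $L^2\langle K\rangle\le\sum_j\mathcal T(\varphi_j)+O(\epsilon)+o(1)$. Since $s_b\ge0$, we also have $\langle\bar s\rangle\ge\alpha(1-|O|)-o(1)$. This proves the upper bound.

The rest of Theorem 1 is contained in the following lower bound.

**Proposition.** *Let $\Psi$ be a sequence of normalized states with $\langle\mathcal H\rangle\to E<\infty$. Some limit texture satisfies*
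$$E\ge\mathcal E(\mathbf m)+\frac{gd}{2\alpha}\int_{|\mathbf m|<1}|\mathbf m|^2 .\tag{4}$$
*If $\langle\mathcal H\rangle-\min\mathcal H\to0$, every limit texture does.*

*Proof. Step 1: fixing the texture.* For $\kappa\in\{1,\frac12,\frac13,\dots\}$ let
$$\ell=\lfloor(\kappa L^2)^{1/(d+2)}\rfloor,\qquad Q=[0,\ell)^d,\qquad Q^+=[-\ell,3\ell)^d .$$
Consider the countably many observables $\bar O(\xi)=N^{-1}\sum_y\xi(y/L)O_y$. Here $\xi$ runs over a real trigonometric basis, and $O_y$ is a component of $\boldsymbol\sigma_y$, or $\sum_es_{y,y+e}$, or $F_{Q^++y}$ for some $\kappa$.

These observables commute with every $h_x$, and their mutual commutators are $o(1)$. Their commutators with $\Pi_b$ are $O(\ell^{d-1}/N)=o(1/L)$, because $F_A$ commutes with $\Pi_b$ unless $b$ crosses the boundary of $A$.

Take a smooth partition $\sum_iG_i^2=1$ of the line, with supports of length $\epsilon$. Let $G$ run over the products $G_{i_k}(\bar O_k)\cdots G_{i_1}(\bar O_1)$ for the first $k$ observables. Then $\sum G^\dagger G=1$. Since $\sum_b\|\chi_b\Psi\|^2\le2dn$, the commutator bounds give
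$$\sum_G\langle G\Psi,\mathcal HG\Psi\rangle=\langle\mathcal H\rangle+o(1).$$
Because $\mathcal H\ge-C$, some piece $G\Psi$ of nonvanishing norm has normalized energy at most $E+o(1)$. In it the $k$ observables lie within $\epsilon+o(1)$ of constants, and the magnetization is that close to a limit texture. If $E$ is minimal, every piece of nonvanishing norm has this energy, and one can be chosen near any prescribed limit texture.

Letting $k\to\infty$ and $\epsilon\to0$ diagonally, we may assume that
$$\big\|\big(\bar O(\xi)-\textstyle\int\xi o\big)\Psi\big\|\to0\tag{5}$$
for all continuous $\xi$. We write the bounded densities $o$ of the three families as $\mathbf m$, $\varepsilon$ and $1-q_\kappa$. Note that $\langle K\rangle\le C/L^2$.

*Step 2: the orbitals.* Let $a_x$ be the column with entries $c^\dagger_{x\nu}h_x$, and let $a(\phi)=N^{-1/2}\sum_x\phi(x/L)^\dagger a_x$. Anticommutation gives
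$$\|a(\phi)\|^2\le N^{-1}\sum_x|\phi(x/L)|^2.\tag{6}$$
Hence $\|[\bar O(\xi),a(\phi)]\|\le C(\ell^d/N)^{1/2}$, and (5) also holds for $a(\phi)\Psi$. For $x\ne y$,
$$\Pi_{xy}a_x=a_y\Pi_{xy},\qquad a_x^\dagger a_y=h_x(1-h_y)\Pi_{xy},\qquad a_x^\dagger a_x=2h_x .\tag{7}$$
For real weights $\omega_x$ it follows that
$$\Big\|\sum_x\omega_xa_x\Psi\Big\|^2=\sum_{x,y}\omega_x\omega_y\Big[\langle h_x\rangle-\tfrac12\langle\chi_{xy}(1-\Pi_{xy})\rangle\Big]+\sum_x\omega_x^2\langle h_x\rangle .\tag{8}$$

Define $\Phi_A(y)=\sqrt N|A|^{-1}\sum_{x\in A+y}a_x\Psi$, with the norm $\|\Phi\|_2^2=N^{-1}\sum_y\|\Phi(y)\|^2$. Let $A,A'$ be translates of $Q$ or $Q^+$ whose union has diameter $R_0$. Equations (2) and (8) give
$$\|\Phi_A-\Phi_{A'}\|_2^2\le C\big(R_0^2/L^2+\ell^{-d}\big).\tag{9}$$
They also show that $\|\Phi_A(y)\|^2-N\langle h_{A+y}\rangle/|A|\to0$ in $L^1$.

Averaging (9) over translations shows that the Fourier modes $|k|>k_0$ of $\Phi_Q$ have total weight at most $Ck_0^{-2}+o(1)$. Each fixed mode is asymptotic to $a(\phi)\Psi$ for a plane wave $\phi$. Apply Gram–Schmidt to the limiting Gram matrix of these vectors. This gives asymptotically orthonormal vectors $\Xi_j=a(\phi_j)\Psi$ that asymptotically span them.

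For $A=Q$ or $Q^+$, the functions $\langle\Xi_j,\Phi_A(y)\rangle$ then converge in $L^2$ to $\mathbb C^2$-valued functions $\varphi_j$, independent of $A$ and $\kappa$. Moreover:

- $N\langle h_x\rangle$ converges weakly to $\rho=\sum_j|\varphi_j|^2$, so $\int\rho=n$;
- $\sum_j|\varphi_j\rangle\langle\varphi_j|\le1$, by (6);
- $\sum_j\|\nabla\varphi_j\|^2<\infty$, by (9).

Truncating $\Phi_A$ to finitely many modes and applying (5) to $\Xi_j$ also gives
$$\langle\Xi_j,O_y\Phi_A(y)\rangle\rightharpoonup o\,\varphi_j .\tag{10}$$
The same holds when $O_y$ is the average $\bar{\boldsymbol\sigma}(y)$ of the spin over $Q^++y$.

*Step 3: local polarization.* The matrix $X_y=\frac12(1-h_y+\boldsymbol\sigma_y\cdot\boldsymbol\tau)$ has entries $c^\dagger_{y\nu}c_{y\nu'}$. It satisfies $X_xa_x=2a_x$. For $x\neq y$ it satisfies $X_ya_x=\Pi_{xy}a_x(1-h_y)$, that is,
$$X_ya_x-a_y=-a_y(1-\tfrac12h_x)(1-\Pi_{xy}).$$
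Let $\bar X(y)$ be its average over $Q^++y$. By (2), for $A=Q$ or $Q+\ell e$,
$$\|\bar X\Phi_A-\Phi_{Q^+}\|_2\le C\ell/L+C\ell^{-d}\le C'\ell/L\tag{11}$$
for large $L$, with $C'$ independent of $\kappa$. By (10), $p\varphi_j=\varphi_j$. Thus the $\varphi_j$ are orbitals, and $|\mathbf m|=1$ on $\Omega=\{\rho>0\}$. Since $\bar{\boldsymbol\sigma}^2\le1+o(1)$ and $\langle\Xi_j,\bar{\boldsymbol\sigma}\Xi_j\rangle\rightharpoonup\mathbf m$, expanding the square gives
$$\int_\Omega\|(\bar{\boldsymbol\sigma}-\mathbf m)\Xi_j\|^2\to0 .\tag{12}$$

Write $F=F_{Q^++y}$. The vector $\sum_{x\in Q^++y}a_xP_{Q^++y}\Psi$ lies in the range of $F$. Hence (3) and (6) give $\|(1-F)\Phi_{Q^+}\|_2^2\le C\ell^{d+2}/L^2\le C\kappa$. By (10), $\int q_\kappa^2\rho\le C\kappa$. As $0\le q_\kappa\le1$, it follows that
$$\int_\Omega q_\kappa\to0\qquad(\kappa\to0).\tag{13}$$

*Step 4: the term $p\nabla\varphi$.* Fix a cube $B$ centered at $0$. Put $B'=B\setminus\{0\}$, $F'_x=F_{B'+x}$, and
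$$D_{x,e}=h_x(1-h_{x+e})(\Pi_{x,x+e}-1)\Psi .$$
Split the kinetic energy into
$$K^s=\lim L^2\sum_{x,e}\|F'_xD_{x,e}\|^2,\qquad K^a=\lim L^2\sum_{x,e}\|(1-F'_x)D_{x,e}\|^2 .$$
Then $K^s+K^a\le\lim L^2\langle K\rangle$, and each of the two is monotone in $B$.

Let $W_e=(L/\ell)(\Phi_{Q+\ell e}-\Phi_Q)$. By (9), $W_e$ is bounded for fixed $\kappa$, and $\langle\Xi_j,W_e\rangle\rightharpoonup\partial_e\varphi_j$. By (11), $\bar XW_e$ is bounded *uniformly* in $\kappa$. Since $F$ commutes with $\bar X$,
$$\bar XW_e=\bar XFW_e+(1-F)\bar XW_e .$$
Take the product with $\Xi_j$, and let $\psi_{j,e}$ be the weak limit of $\langle\Xi_j,FW_e\rangle$. Using (12), and $\|(1-F)\Xi_j\|^2\rightharpoonup q_\kappa$, we obtain
$$\|p\,\partial_e\varphi_j-p\,\psi_{j,e}\|_{L^1(\Omega)}\le C\Big(\int_\Omega q_\kappa\Big)^{1/2}.\tag{14}$$

By telescoping and (7), $FW_e(y)$ is $L\sqrt N$ times an average of the vectors
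$$F(a_{x+e}-a_x)\Psi=FF_{B+x}\,a_xF'_xD_{x,e}.$$
Now $F_{B+x}=|B|^{-1}F'_x(1-h_x)\big(1+\sum_{y\in B'+x}\Pi_{xy}\big)F'_x$. With (7), this gives
$$a_x^\dagger F_{B+x}a_x=(1+|B|^{-1})h_xF'_x .$$
Convexity and Bessel's inequality yield $\sum_{j,e}\|\psi_{j,e}\|^2\le(1+|B|^{-1})K^s$. Let $\kappa\to0$, using (13), (14) and Fatou's lemma. As $\nabla\varphi_j=0$ almost everywhere off $\Omega$,
$$\sum_j\int|p\nabla\varphi_j|^2\le(1+|B|^{-1})K^s .\tag{15}$$

*Step 5: the term $(1-p)\nabla\varphi$.* Let $\mathbf u_r(x)=N\langle h_x\boldsymbol\sigma_{x+r}\rangle$ for fixed $r\neq0$. By (2), replacing $\boldsymbol\sigma_{x+r}$ with its average over a cube of side $\epsilon L$ about $x$ changes $\mathbf u_r$ by $O(\epsilon)$ in $L^1$. Equation (5) applies to that average, so $\mathbf u_r\rightharpoonup\rho\mathbf m$.

With $D'=h_x(\Pi_{x,x+e}-1)\Psi$ we have the exact identity
$$\mathbf u_{\theta_er}(x+e)-\mathbf u_r(x)=N\big[2\operatorname{Re}\langle h_x\Psi,\boldsymbol\sigma_{x+r}D'\rangle+\langle D',\boldsymbol\sigma_{x+r}D'\rangle\big].$$
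Multiply by $LN^{-1}j^i_e(r)\boldsymbol\xi_i(x/L)$, with smooth $\boldsymbol\xi_i$, and sum over $x,e,r,i$. Take $B$ large enough to contain the supports of the flows.

The flows are divergence free, so summation by parts identifies the limit of the left side. On the right, the quadratic term contributes $O(1/L)$. By (3), so does the replacement of $h_x\Psi$ with $\Psi_x=F'_xh_x\Psi$. Therefore
$$\sum_i\int\boldsymbol\xi_i\cdot\partial_i(\rho\mathbf m)=\lim2L\operatorname{Re}\sum_{x,e}\Big\langle\sum_{r\in B'}\mathbf c_r\cdot\boldsymbol\sigma_{x+r}\Psi_x,\ D_{x,e}\Big\rangle,\tag{16}$$
where $\mathbf c_r=\sum_ij^i_e(r)\boldsymbol\xi_i(x/L)$. Here $\rho\mathbf m=\sum_j\varphi_j^\dagger\boldsymbol\tau\varphi_j$ belongs to $W^{1,1}$.

Split $\mathbf c_r$ into its mean over $B'$ and a remainder $\tilde{\mathbf c}_r$. For $e=e_i$ the mean produces $\boldsymbol\xi_i\cdot\mathbf M_x\Psi_x$, where $\mathbf M_x$ is the average spin on $B'+x$. This vector lies in the range of $F'_x$. For continuous $\mathbf m'$, expanding the square gives
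$$\limsup\sum_x\|(\mathbf M_x-\mathbf m'(x/L))\Psi_x\|^2\le\int\rho\,\big(2/|B'|+|\mathbf m-\mathbf m'|^2\big),$$
and we may let $\mathbf m'\to\mathbf m$.

The remainder produces a vector orthogonal to the range of $F'_x$. In the symmetric state $\Psi_x$, the matrix of correlations between the spin components on two distinct sites does not depend on the sites. It is at least $-\|\Psi_x\|^2/(|B'|-1)$, because each squared component of the total spin is nonnegative. Since $\sum_r\tilde{\mathbf c}_r=0$,
$$\Big\|\sum_r\tilde{\mathbf c}_r\cdot\boldsymbol\sigma_{x+r}\Psi_x\Big\|^2\le\frac{|B'|}{|B'|-1}\sum_r|\mathbf c_r|^2\,\|\Psi_x\|^2 .$$

Apply Cauchy–Schwarz and Lemma 2(b) to (16). Then let $B$ grow and $\epsilon\to0$, keeping the symbols $K^s,K^a$ for their limits. The modulus of the left side of (16) is at most
$$2\Big(K^s\int\rho\sum_i(\boldsymbol\xi_i\cdot\mathbf m)^2\Big)^{1/2}+2\Big(\frac{K^a}f\int\rho\sum_i|\boldsymbol\xi_i|^2\Big)^{1/2}.$$
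This extends to bounded measurable $\boldsymbol\xi_i$. Let $\mathbf t_i$ be the component of $\partial_i(\rho\mathbf m)$ perpendicular to $\mathbf m$. Choosing $\boldsymbol\xi_i\perp\mathbf m$ and optimizing gives $f\sum_i\int_\Omega|\mathbf t_i|^2/4\rho\le K^a$.

The $\varphi_j$ are pointwise parallel. At a point of $\Omega$ write $\varphi_j=\zeta_jz$, and complete $z$ to an orthonormal basis $z,z_\perp$. Differentiating $\det(\varphi_j,\varphi_k)=0$ shows that $(1-p)\partial_i\varphi_j=\gamma_i\zeta_jz_\perp$, with $\gamma_i$ independent of $j$. Then $|\mathbf t_i|=2\rho|\gamma_i|$, and so
$$f\sum_j\int|(1-p)\nabla\varphi_j|^2\le K^a .\tag{17}$$
The operator $\sum_j|\varphi_j\rangle\langle\varphi_j|$ has trace $n$ and is at most $1$. Equations (15), (17) and the min–max principle therefore give $\lim L^2\langle K\rangle\ge\Sigma_n(\mathbf m)$.

*Step 6: exchange.* For every unit vector $\hat{\mathbf u}$ we have $s_{xy}\le1-\frac12\hat{\mathbf u}\cdot(\boldsymbol\sigma_x+\boldsymbol\sigma_y)$. Hence $\varepsilon\le d(1-|\mathbf m|)$, which vanishes where $|\mathbf m|=1$.

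Elsewhere we use ground-state Gaussian domination [13]. Its uniform-field case states that, on an even torus of $N$ spins,
$$\sum_bs_b+\tfrac12\boldsymbol\lambda\cdot\sum_x\boldsymbol\sigma_x\le\max\operatorname{spec}\sum_bs_b+N|\boldsymbol\lambda|^2/8d .$$
Apply this to macroscopic cubes, where boundary bonds and holes cost $o(N)$. It gives $\varepsilon+\frac12\boldsymbol\lambda\cdot\mathbf m\le\alpha+|\boldsymbol\lambda|^2/8d$ almost everywhere, for all $\boldsymbol\lambda$. Thus $\varepsilon\le\alpha-\frac d2|\mathbf m|^2$. Since $\langle\bar s\rangle\to\int\varepsilon$, we obtain (4), and with it Theorem 1. ∎

We turn to the level crossing for one hole. Define
$$g_1=\inf\Big\{\frac{\|\nabla u\|^2}{|\{u=0\}|}:\ u\in H^1(\mathbb T^d),\ \|u\|=1,\ |\{u=0\}|>0\Big\}.$$
The mean $\bar u$ obeys $\bar u^2\le1-|\{u=0\}|$, so the Poincaré inequality gives $g_1\ge4\pi^2$. The Dirichlet ground state of a slab of width $2/3$ gives $g_1\le27\pi^2/4$.

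**Theorem 2.** *Let $n=1$. If $g<g_1$, then for all large $L$ the ground states are exactly Nagaoka's multiplet. If $g>g_1$, all limit points of the ground-state ratio $S/S_{\max}$ lie in $[c(g),1-v_0]$, where $c(g)>0$, and $v_0>0$ does not depend on $g$.*

*Proof.* Take $q>2$ below the Sobolev exponent and put $\beta=2/q<1$. The inequality $|\bar u|\,|\{u=0\}|^{1/q}\le\|u-\bar u\|_q\le C\|\nabla u\|$ implies
$$\|\nabla u\|^2\ge c_0\,|\{u=0\}|^\beta\,\|u\|^2 .\tag{18}$$
The same holds for lattice functions, by multilinear interpolation.

For any orbital, $\mathcal T(\varphi)\ge\|\nabla|\varphi|\|^2$, with equality when its direction is constant. Thus $\min\mathcal E$ is the minimum of $\|\nabla u\|^2-g|\{u=0\}|$ over normalized $u$. It is zero for $g<g_1$ and negative for $g>g_1$.

Let $g>g_1$. By (18) a minimizer has $gv>c_0v^\beta$. Comparing minimizers at two couplings shows that $v$ is nondecreasing in $g$. Hence $v\ge v_0=(c_0/2g_1)^{1/(1-\beta)}$. Also $\|\nabla|\varphi|\|^2\le g$, so the Hölder and Sobolev inequalities give $1-v\ge c(g)>0$.

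Minimality forces $|\{\varphi=0\}|=v$ and $\mathcal T(\varphi)=\|\nabla|\varphi|\|^2=\|\nabla\varphi\|^2$. In any real orthonormal basis of $\mathbb C^2$, split the components of $\varphi$ into positive and negative parts. Their Rayleigh quotients average to $\|\nabla\varphi\|^2$, and their zero sets contain that of $\varphi$. By minimality, each nonzero part has the same zero set as $\varphi$. No component changes sign in any basis, so $\varphi$ has constant direction. By Theorem 1, every limit texture then has $|\int\mathbf m|=1-v$. This proves the second assertion.

Now let $g<g'<g_1$. Divide the bonds into $2d$ perfect matchings, and let $\bar s_1$ be the contribution of one of them to $\bar s$. Its singlet projectors commute. Let $\mathsf P_I$ be their joint projection on the set $I$ of singlet bonds. The function $u_I(x)=\|\mathsf P_Ih_x\Psi\|$ vanishes on $2|I|$ sites.

If $\Psi$ is replaced by $P_{B+x}\Psi$, with $B$ of side 5, then $u_I(x+e)=u_I(x)$. Hence (3) gives $\sum_{I,x,e}|u_I(x+e)-u_I(x)|^2\le C\langle K\rangle$. By (18),
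$$\langle\bar s_1^{\,\beta}\rangle\le CL^2\langle K\rangle .\tag{19}$$

Let $\Psi$ be a ground state of $\mathcal H$, with energy $E\le0$. Let $G$ be a function of $\bar s_1$ that rises linearly from $0$ at $\eta$ to $1$ at $2\eta$. Each local term of $\mathcal H$ changes $N\bar s_1$ by at most 2. For fixed $\eta$, therefore,
$$\langle G\Psi,(\mathcal H-E)G\Psi\rangle=-\tfrac12\langle[G,[G,\mathcal H]]\rangle\le C_\eta L^2N^{-2}\|1_{\bar s_1\ge\eta/2}\Psi\|^2=o(1)\langle\bar s\rangle .$$
By Theorem 1 at the coupling $g'$, the left side is at least $[(g'-g)\eta/\alpha-o(1)]\|G\Psi\|^2$. So $\|G\Psi\|^2=o(1)\langle\bar s\rangle$. Summing over the matchings and using (19),
$$\langle\bar s\rangle\le C\eta^{1-\beta}L^2\langle K\rangle+o(1)\langle\bar s\rangle .$$
But $E\le0$ means $L^2\langle K\rangle\le(g/\alpha)\langle\bar s\rangle$. For small $\eta$ and large $L$, both expectations must vanish. Thus $\mathcal H\ge0$, and its kernel is Nagaoka's multiplet.

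Finally, (1) and (2) give $R\le CK$. The Schur complement of $H+2d$ is therefore at least $(1-C/U)K-4(U-CN)^{-1}\sum_bs_b$. For large $L$ this dominates a positive multiple of $\mathcal H$ at the coupling $g'$. Nagaoka's states are exact eigenstates of $H$ with energy $-2d$, so the conclusion holds for $H$. ∎

Theorem 2 gives $U_c=[4\alpha/g_1+o(1)]L^{d+2}$. In two dimensions the exponent of $J_c$ is thus 2. The jump of Ref. [5] survives in large systems, but it ends in a coexistence state of the kind proposed in Refs. [3,4].

The same method gives the rate at which the lowest-spin states approach Nagaoka's state. Let $\Delta$ be the excitation energy of the lowest $S=\frac12$ state of one hole at $U=\infty$. Then
$$2\pi^2f-o(1)\le L^2\Delta\le4\pi^2 .$$
For the upper bound, put the hole in the lowest Dirichlet mode of one half of the torus. Polarize each half, and couple their spins to $S=\frac12$. For the lower bound, every limit texture has $\int\mathbf m=0$. A normalized orbital then has $|\int\varphi|^2\le\max_{|z|=1}\|pz\|^2\le\frac12$. Hence $\mathcal T(\varphi)\ge f\|\nabla\varphi\|^2\ge2\pi^2f$, and the Proposition applies.

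For two holes the variational problem can be solved explicitly.

**Theorem 3.** *Let $n=2$. There is a $g_2$, with $(1-f)g_1\le g_2\le27\pi^2/2$, such that the following hold.*

*For $0\le g<g_2$, which includes $U=\infty$,*
$$E_L=-4d+[2\pi^2(1+f)+o(1)]L^{-2}.$$
*Every limit texture of ground states is then a planar spiral along a lattice axis,*
$$\mathbf m(x)=\mathbf a\cos2\pi x_i+\mathbf b\sin2\pi x_i,\qquad \mathbf a,\mathbf b\ \text{orthonormal}.$$
*For $g>g_2$, every limit texture vanishes on a set whose volume is less than one and at least a positive constant independent of $g$.*

*Proof.* Let $\varphi_1,\varphi_2$ be orthonormal orbitals, and write
$$\mathcal T(\varphi)=f\|\nabla\varphi\|^2+(1-f)\|p\nabla\varphi\|^2 .$$
We bound the two terms separately. For the first we use Bessel's inequality, as in the argument of Li and Yau [14]. Applied to the two columns of $p$, it gives
$$\sum_j\Big|\int\varphi_j\Big|^2\le\int\operatorname{tr}p^2\le1,\qquad\text{so}\qquad\sum_j\|\nabla\varphi_j\|^2\ge4\pi^2 .\tag{20}$$

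For the second, let $Z=2^{-1/2}(\varphi_1,\varphi_2)$ and $u=|Z|$. Define $\mathbf V$ by $Z^\dagger Z=\frac12u(u+\mathbf V\cdot\boldsymbol\tau)$, with $\mathbf V=0$ where $Z=0$. Both $u$ and $\mathbf V$ are Lipschitz functions of $Z$, so they belong to $H^1$. Since $Z$ has rank at most one, $|\mathbf V|=u$. Orthonormality gives $\int u^2=1$ and $\int u\mathbf V=0$.

At a point where $Z=u\,z\,\zeta^\dagger\neq0$, with unit vectors $z,\zeta$, write $p\,\partial_iZ=z[(a+ia')\zeta+b\zeta_\perp]^\dagger$ with $a,a'$ real. Then $\partial_iu=a$ and $|\partial_i\mathbf V|^2=a^2+4|b|^2$. Hence
$$|p\nabla Z|^2\ge\tfrac34|\nabla u|^2+\tfrac14|\nabla\mathbf V|^2 .$$
Every component of $\mathbf V$ is orthogonal to $u$ and has norm at most one. Bessel's inequality for the constant function therefore gives $(\int u)^2+|\int\mathbf V|^2\le1$. By the Poincaré inequality, $\|\nabla u\|^2+\|\nabla\mathbf V\|^2\ge4\pi^2$. Thus $\sum_j\|p\nabla\varphi_j\|^2\ge2\pi^2+\|\nabla u\|^2$. Together with (20),
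$$\mathcal T(\varphi_1)+\mathcal T(\varphi_2)\ge2\pi^2(1+f)+(1-f)\|\nabla u\|^2 .\tag{21}$$

Suppose the left side equals $2\pi^2(1+f)$. Then $u=1$, and $\mathbf V=\sum_i\operatorname{Re}(\mathbf c_ie^{2\pi ix_i})$ lies in the first eigenspace of the Laplacian. The condition $|\mathbf V|=1$ makes each nonzero term a circle, and makes the planes of different terms orthogonal. Only one such plane fits in $\mathbb R^3$.

Equality in (20) gives $p=ZC_0$ for a constant matrix $C_0$, so $p=p^\dagger p=C_0^\dagger Z^\dagger ZC_0$. Hence $\mathbf m$ is an affine function of $\mathbf V$ with unit length. It is a conical spiral of some polar angle $\vartheta$, winding once along one axis, which we take to be the first.

After a global rotation, its orbitals are $\psi z$ with scalar $\psi$ and $z=(\cos\frac\vartheta2,\,e^{2\pi ix_1}\sin\frac\vartheta2)$. The eigenvalues of $\mathcal T$ are
$$\pi^2\Big[(2k_1+1-\cos\vartheta)^2+4\sum_{i>1}k_i^2+f\sin^2\vartheta\Big],\qquad k\in\mathbb Z^d .$$
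The two lowest sum to $2\pi^2[1+f+(1-f)\cos^2\vartheta]$. Since $f<1$, the value $2\pi^2(1+f)$ is attained precisely by the planar spirals.

Define
$$g_2=\inf_{v(\mathbf m)>0}\frac{\Sigma_2(\mathbf m)-2\pi^2(1+f)}{v(\mathbf m)} .$$
Since $u$ vanishes where $|\mathbf m|<1$, (21) gives $g_2\ge(1-f)g_1$. A spiral running along a slab of width $2/3$ has excess energy $9\pi^2/2$ and $v=\frac13$, so $g_2\le27\pi^2/2$.

For $g<g_2$ the minimizers of $\mathcal E$ have $v=0$, and are the planar spirals. For $g>g_2$, (18) and (21) give $gv>(1-f)c_0v^\beta$. Monotonicity in $g$ again makes the resulting lower bound on $v$ uniform. Finally, $v<1$ because $\Sigma_2$ is finite. Theorem 1 completes the proof. ∎

For $g<g_2$, consider the normalized structure factor $N^{-2}\langle|\sum_xe^{2\pi ik\cdot x/L}\mathbf S_x|^2\rangle$ at fixed $k\in\mathbb Z^d$. By Theorem 3 it tends to zero unless $|k|=1$, and its sum over the $2d$ vectors with $|k|=1$ tends to $\frac14$. For $d=2$ these are the four peaks around $\Gamma$ seen in Ref. [5]. The case $k=0$ shows that $S=o(N)$.

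The spiral lies below the best fully polarized state by $[2\pi^2(1-f)+o(1)]/L^2$, a gain due entirely to the dressing. The same effect rules out full polarization for four holes on the square lattice at $U=\infty$. A planar spiral along the diagonal has $\Sigma_4=8\pi^2(1+f)$, which is below the ferromagnetic value $12\pi^2$ because $\pi>3$. By Theorem 1, $S/S_{\max}$ then stays bounded away from one.

We have not shown that the two-hole ground state is exactly a singlet, which would require a much finer energy resolution. Nor have we decided whether the slab attains the infima $g_1$ and $g_2$. The estimates here are for a fixed number of holes, and make no claim about a positive hole density.

---

[1] Y. Nagaoka, Phys. Rev. **147**, 392 (1966); D. J. Thouless, Proc. Phys. Soc. **86**, 893 (1965); H. Tasaki, Phys. Rev. B **40**, 9192 (1989).

[2] B. S. Shastry, H. R. Krishnamurthy and P. W. Anderson, Phys. Rev. B **41**, 2375 (1990); A. Barbieri, J. A. Riera and A. P. Young, *ibid.* **41**, 11697 (1990); G. Pascual and K. Van Houcke, arXiv:2611.26304.

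[3] L. B. Ioffe and A. I. Larkin, Phys. Rev. B **37**, 5730 (1988); V. J. Emery, S. A. Kivelson and H. Q. Lin, Phys. Rev. Lett. **64**, 475 (1990).

[4] E. Eisenberg, R. Berkovits, D. A. Huse and B. L. Altshuler, Phys. Rev. B **65**, 134437 (2002).

[5] K. Kusakabe and H. Aoki, Phys. Rev. B **50**, 12991 (1994).

[6] B. Douçot and X. G. Wen, Phys. Rev. B **40**, 2719 (1989).

[7] Y. Fang *et al.*, Phys. Rev. B **40**, 7406 (1989); B. Tóth, Lett. Math. Phys. **22**, 321 (1991); A. Sütő, Commun. Math. Phys. **140**, 43 (1991).

[8] T. G. Kiely, C. Zhang and E. J. Mueller, *Vacancy-assisted superfluid drag*, arXiv:2502.00542; Y. Zhang and C. D. Batista, arXiv:2607.20726.

[9] J. Bardeen and C. Herring, in *Imperfections in Nearly Perfect Crystals* (Wiley, 1952); M. J. A. M. Brummelhuis and H. J. Hilhorst, J. Stat. Phys. **53**, 249 (1988).

[10] P. Diaconis and L. Saloff-Coste, Ann. Probab. **21**, 2131 (1993); B. Morris and A. Raymer, *Mixing time of the fifteen puzzle*, Electron. J. Probab. **22** (2017).

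[11] P. Diaconis and M. Shahshahani, Z. Wahrsch. Verw. Gebiete **57**, 159 (1981).

[12] L. C. Evans and R. F. Gariepy, *Measure Theory and Fine Properties of Functions* (CRC, 1992), Sec. 6.6.

[13] T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[14] P. Li and S.-T. Yau, Commun. Math. Phys. **88**, 309 (1983).
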